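\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\DeclareMathOperator{\dimh}{dim_H}
\DeclareMathOperator{\dimp}{dim_P}
\DeclareMathOperator{\cdim}{\mathcal{C}dim_H}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Conformal dimension of products]{Conformal dimension of products and minimal subsets of the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve a problem of Bishop and Tyson: a bounded subset of the line has a minimal product with every compact space if and only if its conformal dimension is one. We characterise these sets, and also the sets which keep dimension one under all quasisymmetries of the line, by how well the binary digits of their points can be guessed. The conformal dimension of the product of any bounded subset of the line with the middle-third Cantor set is either as large as possible or zero. The upper bounds come from extending quasisymmetric metrics from a factor to the product.
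\end{abstract}

\maketitle

\section{Introduction}

\emph{Quasisymmetric mappings} are homeomorphisms which distort ratios of distances in a controlled way; the definition is recalled in Section~\ref{sec:prelim}. They are the natural equivalences between boundaries of hyperbolic groups, and between many of the fractals arising in dynamics. They need not preserve the Hausdorff dimension $\dimh$, and Pansu \cite{Pa} extracted an invariant from it by defining the \emph{conformal dimension}
\[
 \cdim X\coloneqq\inf\{\dimh f(X)\colon f\text{ is a quasisymmetry}\}.
\]
A space is \emph{minimal} if $\cdim X=\dimh X$. Background can be found in \cite{He,MT}.

The basic examples of minimal spaces are products. The middle-third Cantor set $\mathbf{C}$ has conformal dimension zero, but $[0,1]\times\mathbf{C}$ is minimal, and so is $[0,1]\times Y$ for every compact $Y\subset\R^n$ \cite{Ty,BT}. In 2001, Bishop and Tyson \cite{BT} asked which sets can take the place of the interval: for which $E\subset\R$ is $E\times Y$ minimal for every compact $Y$?

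\subsection{Main results}
Bishop and Tyson showed that a uniform lower bound on the one-dimensional Hausdorff content of the quasisymmetric images of $E$ is sufficient. Hakobyan \cite{Ha10} gave a condition which allows $E$ to have zero length.

\begin{theorem}[Hakobyan]
Suppose that $E\subset\R$ satisfies $\cdim E=1$ and supports a measure $\mu$ with $r^{1+\varepsilon}\lesssim_\varepsilon\mu(B(x,r))\lesssim_\varepsilon r^{1-\varepsilon}$ for all $\varepsilon>0$, $x\in E$ and $0<r<1$. Then $E\times Y$ is minimal for every compact $Y\subset\R^n$.
\end{theorem}

Bishop, Hakobyan and Williams \cite[Corollary 1.6]{BHW} proved an analogue for Ahlfors regular minimal spaces, and Binder, Hakobyan and Li \cite{BHL} localised Hakobyan's modulus argument. All three results need measures with prescribed growth. Hakobyan asked whether the minimality of $E$ is enough on its own \cite[Question 1.3]{Ha10}. Our first theorem answers both questions. Throughout, $E$ is an arbitrary non-empty subset of $[0,1)$, which covers all bounded sets after rescaling.

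\begin{maintheorem}\label{thm:A}
The product $E\times Y$ is minimal for every compact metric space $Y$ if and only if $\cdim E=1$. In that case $\cdim(E\times Y)=1+\dimh Y$.
\end{maintheorem}

Thus the answer to Hakobyan's question is yes, once we exclude sets of Hausdorff dimension zero, which are minimal for a trivial reason.

To complete the characterisation, we determine which sets have $\cdim E=1$. We also determine which sets satisfy $\dimh f(E)=1$ for all quasisymmetries $f\colon\R\to\R$. Positive length is not enough for either property \cite{Tu}. The second property has been established for various classes of Cantor and Moran sets, for instance in \cite{Ha06,HW,WW,XZ,LLL}, but we know of no earlier criterion that applies to all sets.

Let $x_1x_2\cdots$ be the binary digits of $x\in[0,1)$, chosen not to end in an infinite string of ones. A \emph{guessing rule} is any function $G$ from finite binary words to $\{0,1\}$. Its number of correct guesses up to time $k$ is
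\[
 H_k(x)\coloneqq\#\{1\leq j\leq k\colon G(x_1\cdots x_{j-1})=x_j\}.
\]
A \emph{cluster} of $E$ is a set $K\subsetneq E$ with at least two points such that
\[
 \lambda(K)\coloneqq\dist(K,E\setminus K)/|K|\geq2,
\]
where $|K|$ is the diameter. Given a non-decreasing function $\Phi\colon[2,\infty)\to[0,\infty)$, let $S_k(x)$ be the sum of $\Phi(\lambda(K))$ over the clusters $K\ni x$ with $|K|\geq2^{-k}$. We set
\[
 \gamma(E)\coloneqq\sup_G\inf_{x\in E}\limsup_{k\to\infty}\frac{H_k(x)}{k},
 \qquad
 \gamma_\Phi(E)\coloneqq\sup_G\inf_{x\in E}\limsup_{k\to\infty}\frac{H_k(x)+S_k(x)}{k}.
\]
So $\gamma(E)=0$ means that every rule is wrong almost all of the time on some points of $E$. Success rates of this kind were compared with Hausdorff dimension by Fortnow and Lutz \cite{FL}.

\begin{maintheorem}\label{thm:B}
\leavevmode
\begin{enumerate}
\item If $\gamma_\Phi(E)=0$ for every $\Phi$, then $\cdim E=1$. Otherwise $\cdim E=0$.
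\item If $\gamma(E)=0$, then $\dimh f(E)=1$ for every quasisymmetry $f\colon\R\to\R$, and
\[
 \cdim(E\times Y)=1+\dimh Y
\]
for every compact uniformly perfect space $Y$.
\item If $\gamma(E)>0$, then $\dimh f(E)$ can be made arbitrarily small by a quasisymmetry $f\colon\R\to\R$, and
\[
 \cdim(E\times Y)=0
\]
for every compact uniformly disconnected space $Y$ of finite upper box dimension.
\end{enumerate}
\end{maintheorem}

In particular, $\cdim(E\times\mathbf{C})$ equals $1+\log2/\log3$ when $\gamma(E)=0$, and zero otherwise. The absence of values of $\cdim E$ in $(0,1)$ is a case of Kovalev's theorem \cite{Ko}, although we do not use that theorem.

For factors outside the line we have a sharp inequality in terms of the packing dimension $\dimp$. We use the convention $\infty\cdot0=0$.

\begin{maintheorem}\label{thm:C}
Let $X$ be a bounded metric space with $\dimp X\leq s$, where $0<s<\infty$, and let $Y$ be a compact metric space. Then
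\[
 \cdim(X\times Y)\geq\Bigl(1+\frac{\dimh Y}{s}\Bigr)\cdim X.
\]
For every $s>1$ there is an arc $X$ with $\cdim X=\dimh X=1$ and $\dimp X\leq s$ for which equality holds with $Y=\mathbf{C}$.
\end{maintheorem}

Theorem~\ref{thm:A} is a short deduction from the other two theorems, which we give now.

\begin{proof}[Proof of Theorem~\ref{thm:A} assuming Theorems~\ref{thm:B} and~\ref{thm:C}]
If $\cdim E=1$, then Theorem~\ref{thm:C} with $s=1$ gives
\[
 1+\dimh Y\leq\cdim(E\times Y)\leq\dimh([0,1]\times Y)=1+\dimh Y,
\]
so $E\times Y$ is minimal. Otherwise $\cdim E=0$ by Theorem~\ref{thm:B}(1). If $\dimh E>0$, the product of $E$ with a point is not minimal. If $\dimh E=0$, then part (2) applied to the identity map shows that $\gamma(E)>0$. Part (3) then gives $\cdim(E\times\mathbf{C})=0<\dimh(E\times\mathbf{C})$.
\end{proof}

\subsection{Products and their factors}
Outside the setting of Theorem~\ref{thm:A}, minimality passes between a product and its factors in neither direction. The arcs in Theorem~\ref{thm:C} are minimal, but their products with $\mathbf{C}$ have Hausdorff dimension at least $1+\dimh\mathbf{C}$ and so are not minimal. In the other direction, Hakobyan \cite[Section 1]{Ha10} asked whether a minimal product must have a minimal factor, and whether two sets of dimension less than one can have a product of conformal dimension at least one. Example~\ref{ex:half} settles both questions: there are two compact sets of dimension $1/2$ and conformal dimension zero whose product is minimal.

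The clusters in Theorem~\ref{thm:B}(1) cannot be ignored. A quasisymmetry defined only on $E$ may shrink a very isolated cluster much more than a quasisymmetry of $\R$ can; compare \cite{TV}. Example~\ref{ex:gap} gives a compact set of conformal dimension zero whose images under all quasisymmetries of $\R$ have dimension one.

\subsection{Idea of the proof and structure of the article}
Our upper bounds for products use an idea of Anttila \cite{An}. He lowered the dimension of Bedford--McMullen carpets by choosing a doubling measure on the horizontal axis, using it to assign a cost to each pair of points of the carpet, and minimising the cost over chains. Gaps in the vertical fibres keep the resulting metric from collapsing. In Section~\ref{sec:products} we carry out this construction on $X\times Y$ for uniformly disconnected $Y$. We then restrict an arbitrary quasisymmetric metric to a well-chosen copy $X\times\{y\}$, in the spirit of \cite{BHW} but without any measure on $X$. This proves Theorem~\ref{thm:C}. It also shows that metrics of Anttila's type are optimal for products with regular Cantor sets (Theorem~\ref{thm:formula}).

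Section~\ref{sec:line} supplies the doubling measures. Given a guessing rule, we put almost all of the mass of each interval on a subinterval where the rule is wrong. Points that are often guessed correctly then have very small neighbourhoods. Conversely, a metric of dimension less than one on $E$ singles out, in each interval, a subinterval which the points of $E$ must frequently avoid. This produces a guessing rule.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
All spaces are non-empty. The given metric of a space is written $|x-x'|$, balls $B(x,r)$ are closed and refer to this metric, and products carry the maximum metric. We write $|U|$ for the diameter of $U$, and $|U|_d$ for its diameter in another metric $d$. Rescaling a factor is a bi-Lipschitz change of a product, so we assume that all bounded spaces have diameter at most one. The constants in $\lesssim$ and $\approx$ do not depend on points or scales.

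\subsection{Quasisymmetric mappings}
A homeomorphism $f\colon Z\to Z'$ is a \emph{quasisymmetry} if there is a homeomorphism $\eta$ of $[0,\infty)$ such that
\[
 \frac{|f(x)-f(y)|}{|f(x)-f(z)|}\leq\eta\Bigl(\frac{|x-y|}{|x-z|}\Bigr)\qquad\text{whenever }x\neq z.
\]
A metric $d$ on $Z$ is \emph{quasisymmetric} if the identity $Z\to(Z,d)$ is a quasisymmetry. It is \emph{power quasisymmetric} if one can take $\eta(\tau)=C\max\{\tau^\alpha,\tau^{1/\alpha}\}$ with $0<\alpha\leq1$. If $d$ is quasisymmetric, $x\in U$ and $|U|>0$, then
\begin{equation}\label{eq:enlarge}
 |B(x,\Lambda|U|)|_d\leq2\eta(3\Lambda)|U|_d\qquad\text{for all }\Lambda>0,
\end{equation}
because $U$ contains a point at distance at least $|U|/3$ from $x$.

A bounded space $Z$ is \emph{uniformly perfect} if there is $c>0$ such that for all $z\in Z$ and $0<r\leq1$ some $z'$ satisfies $cr\leq|z-z'|\leq r$. If $Y$ is uniformly perfect, so is $X\times Y$. Every quasisymmetric metric on a uniformly perfect space, or on $\R$, is power quasisymmetric \cite[Theorem 11.3]{He}. A space $Y$ is \emph{uniformly disconnected} if there is $0<\kappa\leq1$ such that every finite sequence $y_0,\dots,y_m$ with $m\geq1$ has a step with $|y_j-y_{j+1}|\geq\kappa|y_0-y_m|$.

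\subsection{Dimensions and measures}
If $\dimh Z<p$, then there are countably many open sets $U_i$ with $\sum_i|U_i|^p<\infty$ such that every point lies in sets $U_i$ of arbitrarily small diameter. Conversely, if $\sum_i|U_i|^p<\infty$ and every point lies in infinitely many $U_i$, then $\dimh Z\leq p$. A \emph{fine cover} of $X$ is a countable family of pairs $(x_i,r_i)\in X\times(0,1]$ such that every point lies in balls $B(x_i,r_i)$ with $r_i$ arbitrarily small.

If $\dimp X<s$, then $X$ is a countable union of sets of upper box dimension less than $s$. If $Y$ is compact and $0<t<\dimh Y$, then Frostman's lemma \cite[Theorem 8.17]{Ma} gives a Borel probability measure on $Y$ with
\begin{equation}\label{eq:frostman}
 \nu(B(y,r))\lesssim r^t.
\end{equation}
We call $Y$ \emph{$t$-regular} if it has a measure with $\nu(B(y,r))\approx r^t$ for $y\in Y$ and $0<r\leq1$. For $t>0$ such a space is uniformly perfect, and it can be covered by $\lesssim r^{-t}$ sets of diameter at most $r$.

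A non-zero Radon measure $\mu$ on $\R$ is \emph{doubling} if adjacent intervals of equal length have comparable measures. Then $\mu$ has no atoms, $x\mapsto\int_0^xd\mu$ is a quasisymmetry of $\R$, and there are $0<\alpha\leq\beta$ with
\begin{equation}\label{eq:doubling}
 (|J|/|I|)^\beta\lesssim\mu(J)/\mu(I)\lesssim(|J|/|I|)^\alpha
\end{equation}
for all bounded intervals $J\subset I$; see \cite[Chapter 13]{He}.

\subsection{Intervals and clusters}
Let $b=2^\ell$. The intervals of \emph{generation $n$} are the sets $[jb^{-n},(j+1)b^{-n})$, and each has $b$ \emph{children} of generation $n+1$. We write $I_n(x)$ for the interval of generation $n$ containing $x$. For $x\in[0,1)$ it corresponds to the first $n\ell$ binary digits of $x$.

If clusters $K'$ and $K$ intersect and $|K'|\leq|K|$, then $K'\subset K$, since every point of $K'$ is within $|K|$ of $K$. If moreover $K'\neq K$, then $|K|\geq\dist(K',E\setminus K')\geq2|K'|$. Hence $S_k(x)$ is a finite sum, and there are only countably many clusters. Let $\widehat K=[\inf K,\sup K]$. It follows from the definition that
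\begin{equation}\label{eq:hulls}
 \dist(x,\widehat K)\geq2|K|\quad\text{and}\quad\dist(\widehat K,\widehat{K'})\geq|K|+|K'|
\end{equation}
whenever $x\in E\setminus K$ and $K'$ is a cluster disjoint from $K$.

\section{Quasisymmetric metrics on products}\label{sec:products}

In this section $X$ is a bounded metric space and $Y$ is a compact one. A \emph{size function} on $X$ is a function $\rho\colon X\times(0,1]\to(0,\infty)$ for which there are a metric $d$ on $X$ and exponents $0<\alpha\leq\beta$ such that
\begin{gather}
 \rho(x,|x-x'|)\approx d(x,x')\qquad\text{if }x\neq x',\label{eq:s1}\\
 \Bigl(\frac rR\Bigr)^\beta\lesssim\frac{\rho(x',r)}{\rho(x,R)}\lesssim\Bigl(\frac rR\Bigr)^\alpha\qquad\text{if }0<r\leq R\leq1\text{ and }|x-x'|\leq R.\label{eq:s2}
\end{gather}
For example, if $\mu$ is doubling on $\R$, then $\rho(x,r)=\mu([x-r,x+r])$ is a size function on $E$ by \eqref{eq:doubling}, with $d(x,x')=|\int_x^{x'}d\mu|$. For $t>0$, let $\dim_t\rho$ be the infimum of those $p>0$ for which $X$ has a fine cover with
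\begin{equation}\label{eq:dimt}
 \sum_i\rho(x_i,r_i)^p\,r_i^{-t}<\infty.
\end{equation}

\subsection{Construction of the metrics}
The next proposition, including the two cases in its proof, is modelled on \cite[Theorem 3.1]{An}.

\begin{proposition}\label{prop:extension}
Let $\rho$ be a size function on $X$ and let $Y$ be uniformly disconnected. Then there is a quasisymmetric metric $D$ on $X\times Y$ such that
\begin{equation}\label{eq:D}
 D(z,z')\approx\rho(x,|z-z'|)
\end{equation}
for all distinct $z=(x,y)$ and $z'=(x',y')$. If $Y$ can be covered by $\lesssim r^{-t}$ sets of diameter at most $r$ for every $0<r\leq1$, then $\dimh(X\times Y,D)\leq\dim_t\rho$.
\end{proposition}

\begin{proof}
Put $\delta(z,z)=0$, and $\delta(z,z')=\rho(x,|z-z'|)+\rho(x',|z-z'|)$ for $z\neq z'$. By \eqref{eq:s1} and \eqref{eq:s2},
\[
 d(x,x')\lesssim\delta(z,z')\approx\rho(x,|z-z'|).
\]
Let $D(z,z')$ be the infimum of $\sum_j\delta(z_j,z_{j+1})$ over all chains $z=z_0,\dots,z_m=z'$. Then $D$ is symmetric, satisfies the triangle inequality, and is at most $\delta$. For the lower bound in \eqref{eq:D}, fix a chain $z_j=(x_j,y_j)$ and let $r=|z-z'|>0$.

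\emph{Case 1: $|x-x_k|\geq r/2$ for some $k$.} The triangle inequality for $d$ gives
\[
 \sum_j\delta(z_j,z_{j+1})\gtrsim d(x,x_k)\approx\rho(x,|x-x_k|)\gtrsim\rho(x,r).
\]

\emph{Case 2: $|x-x_j|<r/2$ for all $j$.} Then $|y-y'|=r$, so some step satisfies $|z_j-z_{j+1}|\geq|y_j-y_{j+1}|\geq\kappa r$. For this step \eqref{eq:s2} gives
\[
 \delta(z_j,z_{j+1})\gtrsim\rho(x_j,\kappa r)\gtrsim\rho(x,r).
\]
This proves \eqref{eq:D}, so $D$ is a metric. By \eqref{eq:s2} it is quasisymmetric, with $\eta(\tau)=C\max\{\tau^\alpha,\tau^\beta\}$.

Finally, take a fine cover satisfying \eqref{eq:dimt}. Each $B(x_i,r_i)\times Y$ is a union of $\lesssim r_i^{-t}$ sets of diameter at most $2r_i$, and these have $D$-diameter $\lesssim\rho(x_i,r_i)$. Every point lies in infinitely many of these sets, so $\dimh(X\times Y,D)\leq p$.
\end{proof}

\subsection{Restriction of metrics to a factor}
Given a quasisymmetric metric $D$ on $X\times Y$ and $y\in Y$, write $d_y(x,x')=D((x,y),(x',y))$. This is a quasisymmetric metric on $X$ with the same function $\eta$.

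\begin{lemma}\label{lem:slice}
Suppose that $Y$ carries a probability measure $\nu$ satisfying \eqref{eq:frostman} with $t>0$, and that $\dimh(X\times Y,D)<p$. Then there are $y\in Y$ and a fine cover $(x_i,r_i)$ of $X$ such that
\[
 \sum_ia_i^p\,r_i^{-t}<\infty,\qquad\text{where }a_i=|B((x_i,y),7r_i)|_D.
\]
\end{lemma}

\begin{proof}
Choose sets $U_i\subset X\times Y$ with $\sum_i|U_i|_D^p<\infty$ such that each point lies in sets $U_i$ of arbitrarily small $D$-diameter, and hence of arbitrarily small diameter. Discard the $U_i$ which are singletons. Their projections to $Y$ form a countable set $N$, and $\nu(N)=0$. For the remaining sets let $r_i=|U_i|$, and let $V_i$ be the closure of the projection of $U_i$ to $Y$. Since $\nu(V_i)\lesssim r_i^t$,
\[
 \int\sum_i|U_i|_D^p\,r_i^{-t}\mathbf 1_{V_i}(y)\,d\nu(y)\lesssim\sum_i|U_i|_D^p<\infty.
\]
Fix $y\notin N$ at which the integrand is finite. Keep those $i$ for which $U_i$ contains a point $(x_i,y)$. The pairs $(x_i,r_i)$ form a fine cover of $X$, and $a_i\lesssim|U_i|_D$ by \eqref{eq:enlarge}.
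\end{proof}

\begin{proposition}\label{prop:fibre}
If $\dimp X\leq s$ with $0<s<\infty$, then every quasisymmetric metric $D$ on $X\times Y$ satisfies
\[
 \dimh(X\times Y,D)\geq\Bigl(1+\frac{\dimh Y}{s}\Bigr)\inf_{y\in Y}\dimh(X,d_y).
\]
\end{proposition}

\begin{proof}
We may assume that $\dimh Y>0$, that the left side is finite, and, by continuity in $s$, that $\dimp X<s$. Let $0<t<\dimh Y$ and $p>\dimh(X\times Y,D)$, and apply Lemma~\ref{lem:slice}. It is enough to show that $\dimh(X',d_y)\leq q\coloneqq ps/(s+t)$ for every $X'\subset X$ of upper box dimension less than some $s'<s$.

For $k\geq0$, consider the indices $i$ such that $2^{-k-1}<r_i\leq2^{-k}$ and $B(x_i,r_i)$ contains a point $x_i'\in X'$. Choose a maximal subfamily $\mathcal J_k$ of these indices for which the points $x_i'$ are $2^{-k}$-separated. Then $\#\mathcal J_k\lesssim2^{ks'}$, and every ball under consideration lies in $B(x_j,7r_j)$ for some $j\in\mathcal J_k$. Hence every point of $X'$ lies in infinitely many of the balls $B(x_j,7r_j)$ with $j\in\mathcal J\coloneqq\bigcup_k\mathcal J_k$. These balls have $d_y$-diameter at most $a_j$.

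If $a_j^{p-q}\geq r_j^t$, then $a_j^q\leq a_j^pr_j^{-t}$. Otherwise $a_j^q\leq r_j^{tq/(p-q)}=r_j^s$. Therefore
\[
 \sum_{j\in\mathcal J}a_j^q\lesssim\sum_ja_j^pr_j^{-t}+\sum_{k\geq0}2^{k(s'-s)}<\infty.\qedhere
\]
\end{proof}

\subsection{Products with Cantor sets}
Together, extension and restriction give an exact formula.

\begin{theorem}\label{thm:formula}
If $Y$ is uniformly disconnected and $t$-regular with $t>0$, then
\[
 \cdim(X\times Y)=\inf\{\dim_t\rho\colon\rho\text{ is a size function on }X\}.
\]
\end{theorem}

\begin{proof}
The upper bound is Proposition~\ref{prop:extension}. For the lower bound, let $D$ be a quasisymmetric metric with $\dimh(X\times Y,D)<p$. Take $y$ from Lemma~\ref{lem:slice}, applied to the regular measure, and put $\rho(x,r)=|B((x,y),r)|_D$. The lemma gives \eqref{eq:dimt}, so we only have to check that $\rho$ is a size function.

The space $X\times Y$ is uniformly perfect, say with constant $c$, so $D$ is power quasisymmetric. For $z=(x,y)$ and any $z'$ with $cr\leq|z-z'|\leq r$, quasisymmetry gives
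\[
 D(z,z')\leq\rho(x,r)\leq|B(z,2r)|_D\lesssim D(z,z').
\]
This implies \eqref{eq:s1} with $d=d_y$. It also shows that $\rho(x',R)\approx\rho(x,R)$ when $|x-x'|\leq R$. Finally, using it at the radii $r$ and $R$, together with the power form of $\eta$, gives \eqref{eq:s2} for $x'=x$, and hence in general.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
The inequality follows from Proposition~\ref{prop:fibre}. For the example, let $\omega$ be an increasing homeomorphism of $[0,1]$ such that $u\mapsto-\log\omega(e^{-u})$ is piecewise linear with slopes alternately $1$ and $1/s$. Make the pieces so long that $\log r/\log\omega(r)$ has lower limit $1$ and upper limit $s$ as $r\to0$. Since $\omega(r)/r$ is non-increasing, $\omega$ is subadditive. Let $X$ be $[0,1]$ with the metric $\omega(|x-x'|)$.

The number of balls of radius $r$ needed to cover $X$ is comparable to $1/\omega^{-1}(r)$. So $X$ has lower box dimension $1$ and upper box dimension $s$. Every arc has Hausdorff dimension at least one, and therefore $\cdim X=\dimh X=1$.

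The function $\rho(x,r)=\omega^{-1}(r)$ is a size function on $X$, with $d$ the Euclidean metric, $\alpha=1$ and $\beta=s$. Let $t=\dimh\mathbf{C}$, $1<s'<s$ and $p>1+t/s'$. Choose radii $r_n\leq2^{-n}$ with $\omega^{-1}(r_n)\leq r_n^{s'}$. Economical covers at these radii form a fine cover for which the sum in \eqref{eq:dimt} is
\[
 \lesssim\sum_n\omega^{-1}(r_n)^{p-1}r_n^{-t}\leq\sum_nr_n^{s'(p-1)-t}<\infty.
\]
Hence $\cdim(X\times\mathbf{C})\leq1+t/s$ by Theorem~\ref{thm:formula}.
\end{proof}

\section{Minimal subsets of the line}\label{sec:line}

Suppose that a child $J(I)$ has been selected in every interval $I\subset[0,1)$ of every generation. We say that $x$ \emph{turns} at step $j$ if $x\notin J(I_j(x))$, and we let $e_n(x)$ be the number of turns at steps $0\leq j<n$. Both directions of Theorem~\ref{thm:B} compare turns with correct guesses.

\subsection{From a guessing rule to a metric}
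The measure below is a variant of Kahane's construction \cite{Ka}, with the heavy child depending on the interval.

\begin{lemma}\label{lem:measure}
Suppose that $\gamma_\Phi(E)>0$, and let $M\geq1$. Then there are $b=2^\ell$ and a doubling measure $\mu$ on $\R$ such that every $x\in E$ satisfies
\begin{equation}\label{eq:small}
 \mu(I_n(x))\,b^{-MS_{n\ell}(x)}\leq b^{-Mn}\qquad\text{for infinitely many }n.
\end{equation}
\end{lemma}

\begin{proof}
Choose $G$ and $c>0$ so that for each $x\in E$ we have $H_k(x)+S_k(x)\geq ck$ for infinitely many $k$. Fix $\ell\geq2$ with $c\ell\geq3$. A child of $I$ is specified by $\ell$ further digits. Let $J(I)$ be a child whose first $\ell-1$ further digits all contradict $G$, with the last digit chosen so that $J(I)$ is neither the first nor the last child. If $x$ does not turn at a step, then $G$ is correct at most once in the corresponding block of digits. Thus $H_{n\ell}(x)\leq n+\ell e_n(x)$. Taking $n=\lceil k/\ell\rceil$, we find infinitely many $n$ with
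\begin{equation}\label{eq:turns}
 \ell e_n(x)+S_{n\ell}(x)\geq3(n-1)-n\geq n.
\end{equation}

Let $\theta=b^{-M\ell}\leq1/b$. Define a probability measure $\mu$ on $[0,1)$ by giving each child of $I$ other than $J(I)$ the proportion $\theta$ of $\mu(I)$, and giving the rest to $J(I)$. Extend $\mu$ periodically to $\R$. Every child receives a proportion of at least $\theta$. Two adjacent intervals of the same generation descend from two siblings, or from two unit intervals, one through last children and the other through first children. All of those children receive exactly the proportion $\theta$, so the two masses differ by a factor of at most $1/\theta$. It follows that $\mu$ is doubling. Since $\mu(I_n(x))\leq\theta^{e_n(x)}$, the estimate \eqref{eq:turns} gives \eqref{eq:small}.
\end{proof}

Next we shrink the clusters.

\begin{lemma}\label{lem:clusters}
Let $\mu$ be doubling on $\R$ and let $\Psi\colon[2,\infty)\to[0,\infty)$ be non-decreasing. There is a quasisymmetric metric $d$ on $E$ such that, for all $x<y$ in $E$,
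\[
 W(x,y)\mu([x,y])\lesssim d(x,y)\leq W(x,y)\mu([x,y]),
\]
where $W(x,y)=\exp\bigl(-\sum_{K\ni x,y}\Psi(\lambda(K))\bigr)$ and the sum is over clusters.
\end{lemma}

\begin{proof}
Put $w(u)=\exp\bigl(-\sum_{K\colon u\in\widehat K}\Psi(\lambda(K))\bigr)$ and $d(x,y)=|\int_x^yw\,d\mu|$. The triangle inequality and the upper bound are immediate.

For the lower bound, let $\mathcal M$ consist of the clusters $K$ which do not contain both $x$ and $y$, and for which $\widehat K$ meets $(x,y)$. By \eqref{eq:hulls}, each $K\in\mathcal M$ has an open interval $\Gamma_K\subset(x,y)$ of length $|K|$ adjacent to $\widehat K$. Every member of $\mathcal M$ lies in a maximal one, and distinct maximal members are disjoint. By \eqref{eq:hulls} again, the intervals $\Gamma_K$ of the maximal members are pairwise disjoint and lie in
\[
 R=(x,y)\setminus\bigcup_{K\in\mathcal M}\widehat K.
\]
Since $\mu(\widehat K)\lesssim\mu(\Gamma_K)$, summing over maximal members gives $\mu([x,y])\lesssim\mu(R)$. On $R$ we have $w=W(x,y)>0$. This proves the lower bound, so $d$ is a metric.

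Let $x,y,z\in E$ be distinct and let $\tau=|x-y|/|x-z|$. A cluster $K$ which contains $x$ and $z$ but not $y$ satisfies
\[
 |x-z|\leq|K|\leq|x-y|/\lambda(K).
\]
So there are no such clusters if $\tau<2$. If $\tau\geq2$, there are at most $\log_2\tau$ of them, and each has $\lambda(K)\leq\tau$. Hence $W(x,y)/W(x,z)$ is at most $1$ in the first case, and at most $\exp(\Psi(\tau)\log_2\tau)$ in the second. Together with \eqref{eq:doubling}, this bounds $d(x,y)/d(x,z)$ by a locally bounded function of $\tau$ which tends to zero with $\tau$. Such a function is dominated by a homeomorphism of $[0,\infty)$.
\end{proof}

\subsection{From a metric to a guessing rule}
The estimate \eqref{eq:gain} below is of the kind used by Hakobyan \cite{Ha10} to distribute mass on Cantor sets with small gaps. Here we use it to select a child.

\begin{proposition}\label{prop:guess}
Let $d$ be a quasisymmetric metric on $E$ with $\dimh(E,d)<1$. Then $\gamma_\Phi(E)>0$ for some $\Phi$. If $d$ is power quasisymmetric, then $\gamma(E)>0$.
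\end{proposition}

\begin{proof}
Fix $q$ with $\dimh(E,d)<q<1$, and choose $b=2^\ell\geq8$ so large that
\[
 (2\eta(8/b))^{q-1}\geq2e\,\eta(4).
\]
Let $3I$ be the closed interval concentric with $I$ and three times as long, and put $h(I)=|E\cap3I|_d$. Note that $h(J)\leq h(I)$ for every child $J$ of $I$. Call $I$ \emph{full} if all of its children meet $E$.

\emph{Step 1: full intervals.} Let $I$ be full, with children $J_1,\dots,J_b$ from left to right, and choose $y_j\in E\cap J_j$. Since $|y_1-y_b|\geq|I|/2$,
\[
 h(I)\leq2\eta(4)\,d(y_1,y_b)\leq2\eta(4)\sum_jh(J_j).
\]
Each $y_j$ is at distance at least $|I|/4$ from $y_1$ or from $y_b$, so $0<h(J_j)\leq2\eta(8/b)h(I)$. By the choice of $b$, these two estimates give
\begin{equation}\label{eq:gain}
 \sum_jh(J_j)^q\geq e\,h(I)^q.
\end{equation}

\emph{Step 2: the rule.} Choose relatively open sets $U_i\subset E$ with $\sum_i|U_i|_d^q<\infty$ such that each point lies in sets $U_i$ of arbitrarily small diameter. If $|U_i|>0$, define $m_i$ by $b^{-m_i-1}<|U_i|\leq b^{-m_i}$. Place a point mass of size $|U_i|_d^q$ in each of the at most $b+1$ intervals of generation $m_i+1$ that meet $U_i$. The sum of all these masses is a finite measure $\nu$. Put $\varphi(I)=\nu(I)/h(I)^q$ whenever $h(I)>0$.

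If $I$ is full, \eqref{eq:gain} allows us to select a child $J(I)$ with $\varphi(J(I))\leq\varphi(I)/e$. If $I$ is not full, select a child $J(I)$ which misses $E$. Let $G$ be the rule which, during the block of $\ell$ digits following the digits of $I$, always guesses the opposite of the corresponding digit of $J(I)$. Each turn produces a correct guess, so
\begin{equation}\label{eq:hits}
 H_{n\ell}(x)\geq e_n(x).
\end{equation}
A point $x\in E$ turns at step $j$ whenever $I_j(x)$ is not full. In particular, an isolated point of $E$ turns at all large steps, and satisfies $\limsup_kH_k(x)/k\geq1/\ell$. From now on, fix a non-isolated $x\in E$ and write $I_n=I_n(x)$, so that $h(I_n)>0$.

\emph{Step 3: generations where $\varphi$ is large.} Call $n$ \emph{active} if some $y\in E$ satisfies $b^{-n-1}<|x-y|\leq b^{-n}$. If $I_n$ is full, then $n$ is active. If $x\in U_i$, then $|U_i|>0$, and some $N\in\{m_i,m_i+1\}$ is active. For this $N$ we have $\nu(I_N)\geq|U_i|_d^q$, and $h(I_N)\leq2\eta(6b)|U_i|_d$ by \eqref{eq:enlarge}. Thus $\varphi(I_N)\geq(2\eta(6b))^{-q}$ for arbitrarily large active $N$.

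Let $n_0$ be the first active generation. At a step without a turn, $\log\varphi$ decreases by at least $1$. At a turn $j$, it increases by at most $\log(h(I_j)/h(I_{j+1}))$. So the generations $N$ just found satisfy
\begin{equation}\label{eq:budget}
 N\leq C_x+e_N(x)+L_N,\qquad L_N\coloneqq\sum_{\substack{n_0\leq j<N\\ x\text{ turns at }j}}\log\frac{h(I_j)}{h(I_{j+1})},
\end{equation}
where $C_x$ does not depend on $N$.

\emph{Step 4: the cost of the turns.} Divide $[n_0,N)$ into ranges $[n,n')$, where $n<n'$ are consecutive active generations. Only ranges containing a turn contribute to $L_N$. Every $j$ with $n<j<n'$ is a turn, so such a range contains at least $(n'-n)/2$ turns. Since $n'$ is active, there is $y\in E\cap3I_{n'}$ with $|x-y|>b^{-n'-1}$, while $3I_n\subset B(x,2b^{-n})$. The contribution of the range is therefore at most
\begin{equation}\label{eq:range}
 \log\frac{h(I_n)}{h(I_{n'})}\leq\log\bigl(2\eta(2b^{n'-n+1})\bigr).
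\end{equation}
Below, $C$ depends only on $\eta$ and $b$. If $d$ is power quasisymmetric, \eqref{eq:range} is at most $C(n'-n)$, and so $L_N\leq2Ce_N(x)$.

In general, \eqref{eq:range} is at most $C$ when $n'=n+1$. When $n'\geq n+2$, put $K=E\cap B(x,b^{-n'})$. Then $b^{-n'-1}<|K|\leq2b^{-n'}$, and $E\setminus K$ is non-empty and at distance at least $b^{-n-1}-b^{-n'}$ from $K$. So $K$ is a cluster with $\lambda(K)\geq b^{n'-n-1}/4\geq2$. Hence \eqref{eq:range} is at most $\Phi(\lambda(K))$, where
\[
 \Phi(\lambda)=\max\{0,\log(2\eta(8b^2\lambda))\}.
\]
Different ranges give different clusters, so $L_N\leq Ce_N(x)+S_{(N+1)\ell}(x)$.

Combining these bounds with \eqref{eq:hits} and \eqref{eq:budget}, we obtain
\[
 \limsup_{k\to\infty}\frac{H_k(x)+S_k(x)}{k}\geq\frac1{(1+2C)\ell},
\]
and the term $S_k(x)$ can be omitted if $d$ is power quasisymmetric. Neither $G$, $\Phi$ nor the right side depends on $x$.
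\end{proof}

\subsection{Conformal dimension of $E$ and its products}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
(1) If $\gamma_\Phi(E)=0$ for all $\Phi$, then $\cdim E=1$ by Proposition~\ref{prop:guess}. Suppose that $\gamma_\Phi(E)>0$, and let $M\geq1$. Take $b$ and $\mu$ from Lemma~\ref{lem:measure}, and take $d$ from Lemma~\ref{lem:clusters} with $\Psi=(M\log b)\Phi$. A cluster $K\ni x$ with $|K|\geq b^{-n}$ contains $E\cap I_n(x)$. So \eqref{eq:small} shows that every $x\in E$ satisfies $|E\cap I_n(x)|_d\leq b^{-Mn}$ for infinitely many $n$. There are $b^n$ intervals of generation $n$ in $[0,1)$, and $\sum_nb^n(b^{-Mn})^{2/M}<\infty$. Hence $\dimh(E,d)\leq2/M$, and $\cdim E=0$.

(2) By Proposition~\ref{prop:guess}, every power quasisymmetric metric on $E$ has dimension at least one. This applies to $|f(x)-f(x')|$ for any quasisymmetry $f$ of $\R$. If $Y$ is uniformly perfect, it also applies to the restrictions $d_y$ of any quasisymmetric metric on $E\times Y$. Proposition~\ref{prop:fibre} with $s=1$ gives $\cdim(E\times Y)\geq1+\dimh Y$, and the reverse inequality holds since $E\subset[0,1]$.

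(3) Let $M\geq1$ and apply Lemma~\ref{lem:measure} with $\Phi=0$. Let $\mathcal I_n$ be the family of intervals $I$ of generation $n$ which meet $E$ and satisfy $\mu(I)\leq b^{-Mn}$. Every point of $E$ lies in a member of $\mathcal I_n$ for infinitely many $n$. As in (1), the quasisymmetry $f(x)=\int_0^xd\mu$ satisfies $\dimh f(E)\leq2/M$.

Now let $t$ exceed the upper box dimension of $Y$, and put $\rho(x,r)=\mu([x-r,x+r])$. Choose $x_I\in E\cap I$ for each $I\in\mathcal I_n$. The pairs $(x_I,b^{-n})$ form a fine cover of $E$, and $\rho(x_I,b^{-n})\lesssim b^{-Mn}$. For $p=(2+t)/M$, the sum in \eqref{eq:dimt} is $\lesssim\sum_nb^nb^{-Mpn}b^{tn}<\infty$. Proposition~\ref{prop:extension} gives $\cdim(E\times Y)\leq(2+t)/M$, and $M$ was arbitrary.
\end{proof}

\subsection{Examples}
For $A\subset\N$ with infinite complement, let
\[
 E_A=\Bigl\{\sum_{j\in A}x_j2^{-j}\colon x_j\in\{0,1\}\Bigr\}\subset[0,1).
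\]
This set is compact, and it is standard that $\dimh E_A$ is the lower density of $A$. If $A$ has density one, then $\gamma(E_A)=0$: given $G$, choose the digits at the places in $A$ to contradict it.

\begin{example}\label{ex:gap}
Let $\N\setminus A$ consist of the integers in $\bigcup_{n\geq2}(n^3,n^3+n]$. Then $\gamma(E_A)=0$. For $x\in E_A$ and $n\geq2$, the points of $E_A$ which share the first $n^3$ digits of $x$ form a cluster $K$ with $|K|\geq2^{-n^3-n-1}$ and $\lambda(K)\geq2^n-1$. So $\gamma_\Phi(E_A)=\infty$ for $\Phi(\lambda)=\lambda$. By Theorem~\ref{thm:B}, $\cdim E_A=0$, although every quasisymmetry of $\R$ maps $E_A$ to a set of dimension one, and $E_A\times\mathbf{C}$ is minimal.
\end{example}

\begin{example}\label{ex:half}
For $i\geq0$ let $k_i=i(i+1)$, and let $B_i$ be the set of integers in $[k_i+2,k_{i+1}]$. Let $A_0$ and $A_1$ be the unions of the $B_i$ over even and odd $i$ respectively, and let $A=A_0\cup A_1$. The sets $E_{A_0}$ and $E_{A_1}$ have dimension $1/2$, so they have conformal dimension zero.

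The map $(u,v)\mapsto u+v$ from $E_{A_0}\times E_{A_1}$ onto $E_A$ is bi-Lipschitz. Indeed, suppose that the digits of $(u,v)$ and $(u',v')$ first differ in the block $B_i$, say with $i$ even. The contributions of this block to $u$ and $u'$ differ by some $\Delta\geq2^{-k_{i+1}}$, and all later digits contribute at most $2^{-k_{i+1}-1}\leq\Delta/2$. So $|u-u'|$ and $|(u+v)-(u'+v')|$ lie in $[\Delta/2,3\Delta/2]$, and $|v-v'|\leq\Delta/2$.

The set $A$ has density one and contains at least one of any two consecutive positive integers. Hence $\gamma(E_A)=0$ and $E_A$ is uniformly perfect, so $\cdim E_A=1$ by Proposition~\ref{prop:guess}. Therefore
\[
 \cdim(E_{A_0}\times E_{A_1})=\dimh(E_{A_0}\times E_{A_1})=1.
\]
\end{example}

\end{document}
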